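\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A short Hilbert space proof of the 2-regularity of Pythagorean triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Erd\H{o}s and Graham asked whether the positive integers can be colored with two colors so that no solution of $x^2+y^2=z^2$ is monochromatic. Heule, Kullmann, and Marek \cite{HKM} showed in 2016 that they cannot, by a SAT computation with a certificate of almost 200 terabytes. Two more proofs appeared in September 2026. Wesley's \cite{Wesley} rests on a $1068\times1068$ matrix that is found and checked by computer. Leng's \cite{Leng} needs no computer, but it relies on the higher order Fourier analysis of multiplicative functions of Frantzikinakis and Host \cite{FH} and on concentration estimates for pretentious multiplicative functions \cite{FKM,FM}.

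An equation that has a monochromatic solution under every coloring with $k$ colors is called \emph{$k$-regular}. For the Pythagorean equation, the cases $k\ge3$ remain open. Frantzikinakis, Klurman, and Moreira \cite{FKM} proved that with any finite number of colors, any two prescribed variables can be made to share a color. Xiao \cite{Xiao} recently obtained a quantitative density version for the two legs.

In this note we prove the two-color theorem using neither a computer nor analytic number theory.

\begin{theorem}\label{ThmMain}
For some positive integer $N$, each $2$-coloring of $\{1,\dots,N\}$ has a monochromatic solution of $x^2+y^2=z^2$.
\end{theorem}

Beyond basic Hilbert space geometry, we use two textbook compactness results: the Markov--Kakutani theorem and Ellis's lemma on idempotents. Primes, multiplicative functions, and the spectral theorem do not appear. Unlike \cite{HKM} and \cite{Wesley}, the argument supplies no numerical value of $N$.

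As in \cite{Leng,Wesley}, we start from the fact that a coloring with no monochromatic triple makes three pair correlations add up to $-1$. The new step is to average this identity over the triples $(2t,t^2-1,t^2+1)$ with a mean on $\Q$ under which $t$ can be replaced both by $\alpha t+\beta$ and by $r+1/s$. Changes of variable then show that two of the three averages are nonnegative and the third is greater than $-1$. Section \ref{SectionProof} contains this argument, and Section \ref{SectionMean} constructs the mean.

\section{Proof}\label{SectionProof}

Suppose that for each $n$ there is a coloring $\chi_n:\{1,\dots,n\cdot n!\}\to\{-1,1\}$ without a monochromatic triple. For each $k\in\Q^\times$, the value $\chi_n(n!\,|k|)$ is defined once $n$ is large. Passing to a pointwise limit along a subsequence gives $\chi:\Q^\times\to\{-1,1\}$ with no monochromatic solution in nonzero rationals. Thus, for $k\ne0$ and $t\ne0,\pm1$,
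\begin{equation}\label{EqIdentity}
\chi(ka)\chi(kb)+\chi(ka)\chi(kc)+\chi(kb)\chi(kc)=-1,\qquad (a,b,c)=(2t,\,t^2-1,\,t^2+1).
\end{equation}

A \emph{mean} is a linear functional $F\mapsto\E_tF(t)$ on the bounded functions $F:\Q\to\mathbb R$ such that $\inf F\le\E_tF(t)\le\sup F$. We fix the mean given by the following lemma, whose proof is in Section \ref{SectionMean}.

\begin{lemma}\label{LemmaMean}
There is a mean such that, for every bounded $F$,
\begin{enumerate}
\item[(i)] $\E_tF(t)=\E_tF(\alpha t+\beta)$ for all $\alpha\in\Q^\times$ and $\beta\in\Q$;
\item[(ii)] $\E_tF(t)=\E_r\E_sF(r+1/s)$.
\end{enumerate}
\end{lemma}

Finite sets have mean zero by (i). In each average we therefore ignore finitely many values of the variable, such as the zeros and poles of a rational function. In an iterated average, the ignored values of the inner variable may depend on the outer one. We never exchange the order of two means.

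For a bounded family $(v_t)$ in a real Hilbert space, define the vector $\E_tv_t$ by $\ip{\E_tv_t}{\eta}=\E_t\ip{v_t}{\eta}$ for all $\eta$. These averages commute with bounded operators and satisfy (i) and (ii).

Let $H$ be the Hilbert space obtained from the bounded real functions on $\Q^\times$, with $\ip gh=\E_kg(k)h(k)$, by dividing out the null vectors and completing. By (i), the formula $(U(q)g)(k)=g(qk)$ defines an action of $\Q^\times$ on $H$ by linear isometries. For a nonzero rational function $R\in\Q(t)$, define an operator $[R]$ of norm at most $1$ by
\[
[R]\xi=\E_t\,U(R(t))\xi .
\]
The coloring $\chi$ is a unit vector in $H$. Averaging \eqref{EqIdentity} over $k$ and then over $t$ gives
\begin{equation}\label{EqSum}
\Big\langle\Big[\frac{2t}{t^2-1}\Big]\chi,\chi\Big\rangle
+\Big\langle\Big[\frac{2t}{t^2+1}\Big]\chi,\chi\Big\rangle
+\Big\langle\Big[\frac{t^2-1}{t^2+1}\Big]\chi,\chi\Big\rangle=-1 .
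\end{equation}

We handle all three terms with Brahmagupta's composition formula. For $d=\pm1$, it says that
\begin{equation}\label{EqCompose}
t=\frac{rs+d}{r+s}=r+\frac{d-r^2}{r+s}
\qquad\text{satisfies}\qquad
t^2-d=\frac{(r^2-d)(s^2-d)}{(r+s)^2}.
\end{equation}
For fixed $r$ with $r^2\neq d$, an affine change of $s$ turns this $t$ into $r+1/s$. Hence
\begin{equation}\label{EqSplit}
\E_tF(t)=\E_r\E_sF\Big(\frac{rs+d}{r+s}\Big).
\end{equation}

\begin{lemma}\label{LemmaPositive}
Let $d=\pm1$ and $R(t)=2t/(t^2-d)$. Then $\ip{[R]\xi}{\xi}=\|[R]\xi\|^2$ for every $\xi\in H$.
\end{lemma}

\begin{proof}
It is enough to show that $\eta=[R]\xi$ is fixed by every $U(q)$, because then $\ip\eta\eta=\E_t\ip{U(R(t))\xi}{\eta}=\ip\xi\eta$.

Put $P=[(t+1)/t]$. By (i), we have $[(t+\alpha)/(t+\beta)]=P$ whenever $\alpha\ne\beta$. For $t=r+1/s$,
\[
\frac{t+1}{t}=\frac{r+1}{r}\cdot\frac{s+1/(r+1)}{s+1/r},
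\]
so (ii) gives $P=P^2$. Writing $\xi=P\xi+(\xi-P\xi)$, we reduce to two cases.

\medskip\noindent
\emph{Case 1: $P\xi=\xi$.} For any $\zeta\in H$ and nonzero $S,T\in\Q(t)$,
\begin{equation}\label{EqCancel}
[S]\zeta=\zeta\quad\Longrightarrow\quad[ST]\zeta=[T]\zeta .
\end{equation}
Indeed, $\|[ST]\zeta-[T]\zeta\|^2\le\E_t\|U(S(t))\zeta-\zeta\|^2=2\|\zeta\|^2-2\ip{[S]\zeta}{\zeta}$ by Cauchy--Schwarz. In particular, replacing a factor $t+\alpha$ of $T$ by $t$ does not change $[T]\xi$.

Let $S(t)=t^2/(t^2-d)$. With $t$ as in \eqref{EqCompose},
\begin{equation}\label{EqFactor}
R(t)=R(r)\,\frac{(s+r)(s+d/r)}{s^2-d},\qquad S(t)=S(r)\,\frac{(s+d/r)^2}{s^2-d}.
\end{equation}
Apply \eqref{EqSplit}. In the inner averages, both displayed numerators may be replaced by $s^2$. So the vector $\zeta=[S]\xi$ satisfies $[R]\xi=[R]\zeta$ and $\zeta=[S]\zeta$. Since $R=S\cdot(2/t)$, it follows from \eqref{EqCancel} that $[R]\xi=[2/t]\zeta$. This vector is fixed by every $U(q)$, since $U(q)[2/t]=[2q/t]=[2/t]$ by (i).

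\medskip\noindent
\emph{Case 2: $P\xi=0$.} We show that $[R]\xi=0$. Form a Hilbert space $K$ as before from the bounded $H$-valued functions of $s$, with $\ip vw_K=\E_s\ip{v(s)}{w(s)}$. For $q,q'\in\Q^\times$ and $\alpha\ne\beta$,
\begin{equation}\label{EqOrthogonal}
\E_s\ip{U(q(s+\alpha))\xi}{U(q'(s+\beta))\xi}=\ip{U(q/q')P\xi}{\xi}=0 .
\end{equation}
Define $v_r\in K$ by $v_r(s)=U\big(R(r)(s+r)(s+d/r)\big)\xi$. By \eqref{EqSplit} and \eqref{EqFactor}, for every $\zeta\in H$ the number $\ip{[R]\xi}{\zeta}$ is the inner product in $K$ of $\E_rv_r$ with the function $s\mapsto U(s^2-d)\zeta$. It therefore suffices to prove that
\[
\|\E_rv_r\|_K^2=\E_r\E_p\ip{v_r}{v_p}_K
\]
is zero.

Fix $r$, put $\delta=d/r-r$, and make the affine substitutions $p=r+\delta u$ and $s\mapsto\delta s-r$. The four factors $s+r$, $s+d/r$, $s+p$, $s+d/p$ become $\delta$ times
\[
s,\qquad s+1,\qquad s+u,\qquad s+\alpha(r,u),\qquad\text{where }\ \alpha(r,u)=\frac{1-u}{1-u+du/r^2}.
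\]
Only the last of these depends on $r$. We obtain $\ip{v_r}{v_p}_K=\ip{g_u}{e_{r,u}}_K$, where
\[
g_u(s)=U\Big(\frac{s(s+1)}{s+u}\Big)\xi,\qquad
e_{r,u}(s)=U\Big(\frac{R(r+\delta u)}{R(r)}\,\big(s+\alpha(r,u)\big)\Big)\xi .
\]
For $u\ne0,1$, the numbers $\alpha(r,u),\alpha(2r,u),\dots,\alpha(nr,u)$ are distinct. By \eqref{EqOrthogonal}, the vectors $e_{r,u},e_{2r,u},\dots,e_{nr,u}$ are then orthogonal, and each has norm $\|\xi\|$. The outer mean is invariant under $r\mapsto jr$, so
\[
\|\E_rv_r\|_K^2=\E_r\E_u\ip{g_u}{e_{r,u}}_K
=\E_r\E_u\Big\langle g_u,\frac1n\sum_{j=1}^ne_{jr,u}\Big\rangle_K\le\frac{\|\xi\|^2}{\sqrt n}.
\]
Letting $n\to\infty$ finishes the proof.
\end{proof}

For the third term of \eqref{EqSum}, we need only exclude its smallest possible value.

\begin{lemma}\label{LemmaStrict}
Let $X(t)=(t^2-1)/(t^2+1)$. Then $\ip{[X]\chi}{\chi}>-1$.
\end{lemma}

\begin{proof}
Otherwise $\E_t\|U(X(t))\chi+\chi\|^2=0$. Say that a nonzero $F\in\Q(r,s)$ has \emph{sign} $\varepsilon\in\{-1,1\}$ if
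\[
\E_r\E_s\|U(F(r,s))\chi-\varepsilon\chi\|^2=0 .
\]
By the triangle inequality, $F$ has at most one sign, and signs multiply under products and quotients. By (i), signs are preserved by $r\mapsto r+h$ for $h\in\Q$, and by $s\mapsto\alpha s+\beta$ for $\alpha,\beta\in\Q(r)$ with $\alpha\ne0$. We will find a function with both signs.

The functions $X(r)$ and $X(s)$ have sign $-1$. By \eqref{EqSplit}, so does $X\big(\frac{rs-1}{r+s}\big)$, and hence so does
\[
\frac{X\big(\frac{rs-1}{r+s}\big)}{X(r)X(s)}=1-\frac{4rs}{(r^2-1)(s^2-1)} .
\]
Now write $(a,b,c)=(2r,r^2-1,r^2+1)$. Substituting $s\mapsto s/b$ shows that
\[
V(s)=\frac{(s-a)^2-c^2}{s^2-b^2}\quad\text{has sign }-1 .
\]
The quotients $V(-s)/V(s)$ and $V(a-s)/V(a+s)$ therefore have sign $1$. They equal
\[
\frac{(s+a)^2-m^2}{(s-a)^2-m^2}
\]
with $m=c$ and $m=-b$, respectively. Put $f(s)=(s+1)/s$ and substitute $s\mapsto2as+a+m$. We find that
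\begin{equation}\label{EqTwoRelations}
f(s)f(s+c/a)\quad\text{and}\quad f(s)f(s-b/a)\quad\text{have sign }1 .
\end{equation}
Since $(b+c)/a=r$, dividing these and translating $s$ shows that $f(s+r)/f(s)$ has sign $1$. Then so does $f(s+r+h)/f(s)$ for each $h\in\Q$. Dividing and translating once more, we see that $f(s+h)/f(s)$ has sign $1$. This function does not involve $r$, so
\[
\E_s\big\|U\big(f(s+h)/f(s)\big)\chi-\chi\big\|^2=0\qquad\text{for every }h\in\Q .
\]
We may thus let $h$ depend on $r$. Taking $h=1$ and $h=c/a$ shows that $f(s+1)/f(s+c/a)$ has sign $1$. By \eqref{EqTwoRelations}, so does $f(s)f(s+1)=(s+2)/s$. An affine substitution now gives sign $1$ to $(s+\alpha)/(s+\beta)$ for all $\alpha,\beta\in\Q(r)$. But $V$ is a product of two such functions, a contradiction.
\end{proof}

By Lemmas \ref{LemmaPositive} and \ref{LemmaStrict}, the left side of \eqref{EqSum} is greater than $-1$. This contradiction proves Theorem \ref{ThmMain}, given Lemma \ref{LemmaMean}.

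\begin{remark}
Lemma \ref{LemmaPositive} also gives a short proof of the result of \cite{FKM} quoted in the introduction. In a finite coloring of $\Q^\times$, some color class $A$ has $\ip{1_A}{1}>0$, and
\[
\ip{[R]1_A}{1_A}=\|[R]1_A\|^2\ge\ip{[R]1_A}{1}^2=\ip{1_A}{1}^2>0 .
\]
So $A$ contains $k$ and $kR(t)$ for some $k$ and $t$. Up to sign, these are the two legs of a rational right triangle if $d=1$, and its hypotenuse and a leg if $d=-1$. The limiting argument at the start of this section transfers the conclusion to the positive integers.
\end{remark}

\section{Construction details}\label{SectionMean}

We use the following two classical facts.
\begin{itemize}
\item \emph{The Markov--Kakutani theorem} \cite[Section V.10]{DS}. Commuting continuous affine self-maps of a nonempty compact convex subset of a Hausdorff topological vector space have a common fixed point.
\item \emph{Ellis's lemma} \cite{Ellis}. Let $(M,*)$ be a nonempty semigroup with a compact Hausdorff topology in which $\mu\mapsto\mu*\nu$ is continuous for each $\nu$. Then $\mu*\mu=\mu$ for some $\mu\in M$.
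\end{itemize}

\begin{proof}[Proof of Lemma \ref{LemmaMean}]
The means form a nonempty convex set that is compact in the weak-$*$ topology. By Markov--Kakutani, the closed convex subset of translation invariant means is nonempty. Dilations preserve this subset, so a second application shows that the compact set $M$ of means satisfying (i) is nonempty.

For $\mu,\nu\in M$, define a mean by
\[
(\mu*\nu)(F)=\mu_r\nu_sF(r+1/s),
\]
where subscripts name the variables being averaged. This is continuous in $\mu$. It lies in $M$ because $\alpha(r+1/s)+\beta=(\alpha r+\beta)+1/(s/\alpha)$. For associativity, note that
\[
\frac1{s+1/u}=\frac1s+\frac1{-s^2u-s}.
\]
Since $\nu$ is invariant under $u\mapsto-s^2u-s$ for each $s\ne0$, we get
\[
(\lambda*(\mu*\nu))(F)=\lambda_r\mu_s\nu_uF\Big(r+\frac1{s+1/u}\Big)
=\lambda_r\mu_s\nu_uF\Big(r+\frac1s+\frac1u\Big)=((\lambda*\mu)*\nu)(F).
\]
Ellis's lemma gives $\E\in M$ with $\E*\E=\E$, which is (ii).
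\end{proof}

The proof of Theorem \ref{ThmMain} is now complete, and we close with the reason for choosing the operation $*$. The affine maps are the M\"obius maps that fix $\infty$. One can therefore picture a mean in $M$ as a random point $s$ infinitely close to $\infty$, and $r+1/s$ as a random point infinitely close to $r$. By (i), every rational M\"obius map sending $\infty$ to $r$ produces the same random point. Property (ii) says that two such perturbations have the same effect as one. This is what lets a single mean work both with affine substitutions and with the group law \eqref{EqCompose}, which for $d=-1$ is addition of angles.

\section*{Acknowledgments}

The use of \eqref{EqIdentity} and of multiplicative averaging in this problem is taken from Leng \cite{Leng} and Wesley \cite{Wesley}. Leng's proof is the closest to ours, and it contains an analogue of Lemma \ref{LemmaPositive} for a different average. The two cases of that lemma play the roles of the pretentious and aperiodic cases in \cite{FKM}, where averaging over dilations of a parameter is also the source of positivity. Removing the factor $s^2-d$ by composition and Cauchy--Schwarz is modeled on the use of K\'atai's criterion in \cite{FH}. Affinely invariant averages on fields were used in Ramsey theory by Bergelson and Moreira \cite{BM}. Obtaining projections from idempotents is a standard device of ergodic Ramsey theory; see \cite{Bergelson}.

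\begin{thebibliography}{99}

\bibitem{Bergelson}
V.~Bergelson.
Ergodic Ramsey theory---an update.
In \emph{Ergodic Theory of $\mathbb Z^d$-Actions}, London Math. Soc. Lecture Note Ser. 228, pages 1--61. Cambridge University Press, 1996.

\bibitem{BM}
V.~Bergelson and J.~Moreira.
Ergodic theorem involving additive and multiplicative groups of a field and $\{x+y,xy\}$ patterns.
\emph{Ergodic Theory Dynam. Systems}, 37:673--692, 2017.

\bibitem{DS}
N.~Dunford and J.~T. Schwartz.
\emph{Linear Operators, Part I}.
Interscience, 1958.

\bibitem{Ellis}
R.~Ellis.
Distal transformation groups.
\emph{Pacific J. Math.}, 8:401--405, 1958.

\bibitem{FH}
N.~Frantzikinakis and B.~Host.
Higher order Fourier analysis of multiplicative functions and applications.
\emph{J. Amer. Math. Soc.}, 30:67--157, 2017.

\bibitem{FKM}
N.~Frantzikinakis, O.~Klurman, and J.~Moreira.
Partition regularity of Pythagorean pairs.
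\emph{Forum Math. Pi}, 13:e5, 2025.

\bibitem{FM}
N.~Frantzikinakis and A.~Mountakis.
Recurrence for pretentious systems along generalized Pythagorean triples.
arXiv:2508.09778, 2025.

\bibitem{HKM}
M.~J.~H. Heule, O.~Kullmann, and V.~W. Marek.
Solving and verifying the Boolean Pythagorean triples problem via cube-and-conquer.
In \emph{SAT 2016}, Lecture Notes in Comput. Sci. 9710, pages 228--245. Springer, 2016.

\bibitem{Leng}
J.~Leng.
A new proof of two-color partition regularity of Pythagorean triples.
arXiv:2609.34676, 2026.

\bibitem{Wesley}
W.~J. Wesley.
An elementary proof of the 2-regularity of Pythagorean triples.
arXiv preprint, September 2026.

\bibitem{Xiao}
R.~Xiao.
Pythagorean pairs in boxes of prime powers.
arXiv:2610.11965, 2026.

\end{thebibliography}

\end{document}
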